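\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}

\begin{document}

\title{Lefschetz fibrations have slope greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nontrivial Lefschetz fibration over $S^2$ has slope greater than $1$.
We also realize, in each genus $g\geq 3$, all lattice points between a line of slope $2$ and Xiao's slope line.
\end{abstract}

\maketitle

\section{Introduction}
After blowing up, every closed symplectic $4$-manifold carries a Lefschetz fibration \cite{Do}, and conversely a Lefschetz fibration of genus at least two has a symplectic total space \cite{GS}.
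One may therefore ask which numerical restrictions on fibred complex surfaces remain true for Lefschetz fibrations.
This paper is about lower bounds for the slope.

All Lefschetz fibrations below are relatively minimal, have fiber genus $g\geq 2$ and have at least one singular fiber.
For a closed $4$-manifold with signature $\sigma$ and Euler characteristic $e$, write $K^2=3\sigma+2e$ and $\chi_h=(\sigma+e)/4$.
A genus-$g$ Lefschetz fibration $f:X\to S^2$ with $n$ singular fibers has the relative invariants
\[
\chi_f=\chi_h+(g-1)=\frac{\sigma+n}{4},\qquad K_f^2=K^2+8(g-1)=3\sigma+2n .
\]
The integer $\chi_f$ is positive (see \cite[\S2.2]{CK}), and $\lambda_f=K_f^2/\chi_f$ is the \emph{slope} of $f$.
Let $m(g)$ be the infimum of the slopes in genus $g$.

Xiao \cite{Xi} proved that $\lambda_f\geq 4-4/g$ if $f$ is holomorphic.
The same bound holds for hyperelliptic Lefschetz fibrations, which gives $m(2)=2$, and Hain conjectured it in general (see \cite{ABKP,EN}).
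Monden \cite{Mo} disproved this for every $g\geq 3$, with simply connected non-spin examples of slope $4-4/g-1/(3g)$.
\c{C}engel and Korkmaz \cite{CK} then found slopes decreasing to $2$ in each genus $g\geq 3$.
More recently, Altun\"oz and \c{C}engel realized every rational slope in $(2,8)$ in large genus \cite{AC1}, and slopes near $2$ with prescribed fundamental group \cite{AC2}.
No slope below $2$ is known, and the expected answer is the following.

\begin{conj}[\c{C}engel--Korkmaz {\cite[\S5]{CK}}, following a suggestion of Baykur and Hamada]\label{conj}
$m(g)=2$ for all $g\geq 2$.
\end{conj}

In the other direction, the best general estimate that we know of is Stipsicz's inequality $K_f^2\geq 4g-4$ \cite{St}.
It shows that each slope is positive, but it does not exclude a sequence of slopes tending to $0$, even for a fixed $g\geq 3$.
Our main result is a lower bound that depends on neither $g$ nor $\chi_f$.

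\begin{thm}\label{main}
Every Lefschetz fibration $f:X\to S^2$ satisfies $K_f^2>\chi_f$, that is, $\lambda_f>1$.
Consequently $1\leq m(g)\leq 2$ for all $g\geq 2$.
\end{thm}

There is no hypothesis on the fundamental group, on sections or on reducible fibers.
The theorem does not settle Conjecture~\ref{conj}: we do not know whether slopes between $1$ and $2$ occur.

The constant $1$ has a meaning on the moduli space $\overline{\mathcal M}_g$ of stable curves.
Let $\mathcal H_g$ be the Hodge line bundle and $\delta$ the boundary class.
Cornalba and Harris \cite{CH} proved that $a\,c_1(\mathcal H_g)-b\,\delta$ is ample exactly when $a>11b>0$.
A Lefschetz fibration $f$ gives a sphere $\phi_f:S^2\to\overline{\mathcal M}_g$ \cite{Sm}, which need not be holomorphic.
It nevertheless has positive degree on all of these classes.

\begin{cor}\label{moduli}
Let $f:X\to S^2$ be a Lefschetz fibration with $n$ singular fibers. Then $\sigma(X)>-7n/11$, and
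\[
\langle a\,c_1(\mathcal H_g)-b\,\delta,\ [\phi_f(S^2)]\rangle>0\qquad\text{whenever } a\geq 11b>0 .
\]
\end{cor}

The inequality also passes to fibrations over the torus.

\begin{cor}\label{torus}
The total space of every Lefschetz fibration over $T^2$ satisfies $K^2\geq\chi_h$.
\end{cor}

Our second theorem strengthens the existence results of \cite{Mo} and \cite{CK}.
Along the sequences of \cite{CK} whose slopes tend to $2$, the difference $K_f^2-2\chi_f$ grows like $\sqrt{\chi_f}$.
In fact this difference can be kept bounded, and there are no gaps.

\begin{thm}\label{geography}
For each $g\geq 3$ there is a constant $C_g$ such that every pair of integers $(x,y)$ with
\[
2x+C_g\leq y\leq (4-4/g)\,x
\]
equals $(\chi_f,K_f^2)$ for a genus-$g$ Lefschetz fibration over $S^2$ whose total space is simply connected, minimal and non-spin.
\end{thm}

Thus, if Conjecture~\ref{conj} is true, Theorem~\ref{geography} accounts for all violations of Xiao's inequality outside a strip of bounded width.

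Here is the idea behind Theorem~\ref{main}.
After a fiber sum with a fixed fibration, we show that the leading coefficient of the Donaldson series in the direction of the fiber is $\pm 2^{2+K^2-\chi_h}$.
This coefficient is a rational number whose denominator is bounded in terms of $g$, so $K^2-\chi_h$ is bounded below in terms of $g$.
Repeated fiber sums remove the additive constant.

The power of $2$ is the one predicted by Witten's conjecture \cite{Wi}.
The quantity $K^2-\chi_h$ also governs the superconformal simple type conjecture of Mari\~no, Moore and Peradze \cite{MMP}, which suggests a bound of the present kind and which Feehan and Leness \cite{FL} derived from a hypothesis on gluing $SO(3)$ monopoles.
We assume neither conjecture.
Our main tools are Mu\~noz's gluing theorem \cite{Mu} and the rational blowdown formula of Fintushel and Stern \cite{FS}.
The closest earlier work on Donaldson invariants of Lefschetz fibrations is that of Kronheimer and Mrowka \cite{KM2} and Sivek \cite{Si}, who proved nonvanishing theorems.
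Here we need the exact value of the coefficient.

\section{Preliminaries}
From now on $g\geq 3$ unless stated otherwise.
Let $\Gamma_g$ be the mapping class group of the closed oriented surface $\Sigma_g$.
A \emph{curve} is an isotopy class of essential simple closed curves, and $t_c$ is the right handed Dehn twist about $c$.
A curve has \emph{type} $0$ if it is nonseparating, and type $h$, where $1\leq h\leq [g/2]$, if it bounds a subsurface of genus $h$.

\begin{defn}
A \emph{positive word} is a word in the letters $t_c$, without inverses.
It is a \emph{positive relator} if it represents $1\in\Gamma_g$.
We write $U\sim V$ if $U$ and $V$ are related by elementary transformations $t_at_b\leftrightarrow t_{t_a(b)}t_a$.
For $\phi\in\Gamma_g$, the word $\phi(U)$ is obtained from $U$ by replacing each $t_c$ with $t_{\phi(c)}$.
\end{defn}

We use two immediate consequences of the definition.
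\begin{itemize}
\item[(H1)] If $\varrho$ is a positive relator, then $\varrho U\sim U\varrho$ for every positive word $U$.
\item[(H2)] Any chosen letters of a positive word can be moved to the front, unchanged and in their original order, by the moves $t_at_b\to t_bt_{t_b^{-1}(a)}$.
\end{itemize}

A positive relator $\varrho$ determines a Lefschetz fibration $X_\varrho\to S^2$, and every Lefschetz fibration over $S^2$ arises in this way \cite{GS}.
Its isomorphism class is unchanged by $\sim$ and by $\varrho\mapsto\phi(\varrho)$.
We denote its relative invariants by $\chi(\varrho)$ and $K^2(\varrho)$, and the number of letters of type $h$ by $n_h(\varrho)$.
The product of two relators corresponds to a fiber sum, and all of these numbers are additive.

Let $c_1,\dots,c_{2g+1}$ be a maximal chain of curves on $\Sigma_g$.
The hyperelliptic relator
\[
h_g=(t_{c_1}\cdots t_{c_{2g}}t_{c_{2g+1}}^2t_{c_{2g}}\cdots t_{c_1})^2
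\]
has $\chi(h_g)=g$ and $K^2(h_g)=4g-4$.
It expresses $t_{c_1}^{-1}$ as a positive word.
Since $\Gamma_g$ is generated by conjugates of $t_{c_1}$, every mapping class is represented by a positive word.

If $P\subset\Sigma_g$ is a four-holed sphere with boundary curves $d_1,\dots,d_4$, the \emph{lantern relation} reads
$t_{d_1}t_{d_2}t_{d_3}t_{d_4}=t_{x_1}t_{x_2}t_{x_3}$.
The curves $x_1,x_2,x_3\subset P$ realize the three partitions of the $d_i$ into two pairs.

\begin{prop}[Endo--Nagami \cite{EN}, Endo--Gurtas \cite{EG}]\label{subst}
{\rm (1)} Let $\varrho=t_{d_1}t_{d_2}t_{d_3}t_{d_4}U$ be a positive relator and let $\varrho'=t_{x_1}t_{x_2}t_{x_3}U$. Then $\chi(\varrho')=\chi(\varrho)$ and $K^2(\varrho')=K^2(\varrho)+1$.
The manifold $X_{\varrho'}$ is the rational blowdown of $X_\varrho$ along the sphere of square $-4$ formed by $P$ and the Lefschetz thimbles of the four letters $t_{d_i}$.

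{\rm (2)} Let $d,e$ be the boundary curves of a regular neighborhood of $c_1\cup c_2\cup c_3$, so that $t_dt_e=(t_{c_1}t_{c_2}t_{c_3})^4$.
Replacing the left side by the right side in a positive relator changes the signature by $-6$. It therefore increases $\chi$ by $1$ and $K^2$ by $2$.
\end{prop}

Let $G$ be the group generated by symbols $t_c$, one for each curve, subject to $t_at_b=t_{t_a(b)}t_a$.
Let $Z$ be the kernel of the surjection $G\to\Gamma_g$.
Conjugation by $\gamma\in G$ sends $t_c$ to $t_{\gamma(c)}$, so $Z$ is central.
The next lemma is a weak form of the stable classification of Lefschetz fibrations \cite{Au,EHKT}. We include its short proof.

\begin{lem}\label{group}
{\rm (1)} Let $\mathcal S$ be a nonempty set of positive relators, closed under $\sim$ and under multiplication by arbitrary positive relators.
Let $v:\mathcal S\to\R$ be invariant under $\sim$ and satisfy $v(\varrho_1\varrho_2)=v(\varrho_1)+v(\varrho_2)$.
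Then $v$ is induced by a homomorphism $Z\to\R$.

{\rm (2)} $\dim Z\otimes\Q\leq [g/2]+2$.
\end{lem}

\begin{proof}
(1) Let $M$ be the monoid of positive words modulo $\sim$, and let $\mathcal R$ be the submonoid of relators, including the empty word.
By (H1), $\mathcal R$ is central, so we can form the monoid of fractions $M[\mathcal R^{-1}]$.
Every letter is the first letter of a relator, and hence has a right inverse in $M[\mathcal R^{-1}]$.
So $M[\mathcal R^{-1}]$ is a group. It is then the universal group of $M$, which is $G$.

It follows that every element of $Z$ has the form $\varrho_1\varrho_2^{-1}$ with $\varrho_i\in\mathcal R$, and that $\varrho_1\varrho_2^{-1}=\varrho_3\varrho_4^{-1}$ if and only if $\varrho_1\varrho_4\nu\sim\varrho_3\varrho_2\nu$ for some $\nu\in\mathcal R$.
After multiplying by an element of $\mathcal S$, we may assume that all of these relators lie in $\mathcal S$.
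Thus $\varrho_1\varrho_2^{-1}\mapsto v(\varrho_1)-v(\varrho_2)$ is a well-defined homomorphism, and it induces $v$.

(2) The central extension gives an exact sequence $H_2(\Gamma_g)\to Z\to H_1(G)$.
Two generators of $G$ of the same type are conjugate, so $H_1(G)$ has rank at most $[g/2]+1$.
Finally, $H_2(\Gamma_g;\Q)\cong\Q$ for $g\geq 3$ \cite{Ha,KS}.
\end{proof}

In particular, $\chi$, $K^2$ and the $n_h$ are homomorphisms on $Z$.

We now collect what we need about Donaldson invariants.
Let $X$ be a closed, oriented, simply connected smooth $4$-manifold with $b^+>1$ odd.
For $w\in H^2(X;\Z)$, the Donaldson invariant $D_{X,w}$ is a linear function on $\mathrm{Sym}^*(H_0(X)\oplus H_2(X))$; we omit $w$ when it is zero.
Let $\mathbf x\in H_0(X)$ be the class of a point.
We call $X$ \emph{standard} if, in addition, it has simple type, meaning that $D_{X,w}(\mathbf x^2z)=4D_{X,w}(z)$ for all $w$ and $z$.
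The Donaldson series is then $\D_{X,w}(\beta)=D_{X,w}((1+\mathbf x/2)e^{\beta})$ for $\beta\in H_2(X;\R)$.

\begin{itemize}
\item[(D1)] \cite[Theorem 1.7]{KM}.
If $X$ is standard, there are finitely many characteristic classes $\kappa_s\in H^2(X;\Z)$, the \emph{basic classes}, and nonzero rational numbers $a_s$ such that
\[
\D_{X,w}(\beta)=e^{\beta\cdot\beta/2}\sum_s(-1)^{(w^2+\kappa_s\cdot w)/2}a_s\,e^{\kappa_s\cdot\beta}\qquad\text{for all } w.
\]
If $S\subset X$ is a connected oriented surface of genus $h\geq 1$ with $[S]\neq 0$ and $S\cdot S\geq 0$, then $|\kappa_s\cdot S|+S\cdot S\leq 2h-2$.

\item[(D2)] \cite[Theorem 8.1]{KM}.
If $X$ contains a connected oriented surface of genus $h\geq 2$ and square $2h-2$, then $X$ has simple type.

\item[(D3)] For an integral class $\beta$, the number $D_X(\mathbf x^i\beta^j)$ is rational, and its denominator divides an integer that depends only on $i$ and $j$.
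This is part of the construction of the invariants \cite[\S2]{KM}, \cite[\S9.2]{DK}.
Indeed, $D_X(z)=\pm D_{X\#\overline{\mathbb{CP}}{}^2,E}(Ez)$, where $E$ is the exceptional class.
The classes $4\mu(\mathbf x)$, $4\mu(\beta)$ and $4\mu(E)$ are integral, and evaluating a monomial in them amounts to counting points with signs in a moduli space cut down by their geometric representatives.
\end{itemize}

Suppose that $X$ is standard and that $F\subset X$ is a surface of genus $g$ and square $0$ whose homology class is primitive.
By (D1), each $\kappa_s\cdot F$ is an even integer of absolute value at most $2g-2$.
Put
\[
A(X,F)=\Bigl|\sum_{\kappa_s\cdot F=2g-2}a_s\Bigr| .
\]
Up to sign, this is the coefficient of $e^{(2g-2)t}$ in $\D_X(tF)$.

\begin{itemize}
\item[(D4)] \cite[Theorem 9 and Corollary 13]{Mu}.
Let $(X_1,F_1)$ and $(X_2,F_2)$ be two such pairs, and let $(X,F)$ be a connected sum of $X_1$ and $X_2$ along $F_1$ and $F_2$.
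If $X$ is standard, then
\[
A(X,F)=2^{7g-9}A(X_1,F_1)\,A(X_2,F_2).
\]
(Mu\~noz gives this identity for the sums of coefficients of basic classes with prescribed restrictions to the two halves of $X$. Adding over all restrictions of degree $2g-2$ on $F$ gives the form stated here.)

\item[(D5)] \cite[Lemma 5.2]{FS}.
Let $X$ be standard, and let $X'$, also standard, be its rational blowdown along a sphere $S$ of square $-4$.
Then $\D_{X'}=\D_X-\D_{X,S}$ on classes supported in the complement of $S$.

\item[(D6)] \cite{KM,FS}.
For $k\geq 2$, the elliptic surface $E(k)$ with fiber class $T$ has $\D_{E(k)}(\beta)=e^{\beta\cdot\beta/2}\sinh^{k-2}(T\cdot\beta)$.
\end{itemize}

\section{Proofs of the main results}
Put $\eta=h_g^2$.
The manifold $X_\eta$ is the double cover of $\mathbb{CP}^1\times\mathbb{CP}^1$ branched along a smooth curve of bidegree $(2g+2,4)$.
One projection gives the genus-$g$ fibration. The other exhibits $X_\eta$ as $E(g+1)$, and the fibers of the two projections have intersection number $2$ (see \cite[\S7.3 and \S8.4]{GS}).

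\begin{defn}
A positive relator $\varrho$ is \emph{large} if $\varrho\sim\phi(\eta)U$ for some $\phi\in\Gamma_g$ and some positive word $U$, possibly empty.
\end{defn}

By (H1), the product of a large relator and any positive relator, in either order, is large.

We shall use two kinds of surfaces in $X_\varrho$.
Fix a base fiber $F_0$ and vanishing paths corresponding to the letters of $\varrho$.
Over each path lies a thimble, which is a disk bounded by the vanishing cycle in $F_0$.
Suppose that $R\subset F_0$ is a connected subsurface whose $k$ boundary curves are the vanishing cycles of $k$ distinct letters.
Adding their thimbles to $R$ gives a closed surface $\widehat R$ with the same genus as $R$ and with square $-k$.

Next, suppose that $\varrho=\varrho_1\cdots\varrho_r$ is a product of positive relators, and choose a nonseparating letter of $\varrho_i$.
There is a circle in the base that crosses each vanishing path of $\varrho_i$ once and misses the base point and all other paths.
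The monodromy around it is trivial, so its preimage is $\Sigma_g\times S^1$.
Take a curve $b$ that meets the chosen vanishing cycle once.
Then $b\times S^1$ is a torus of square $0$ that meets the chosen thimble transversely in one point, and misses $F_0$ and the thimbles of all $\varrho_j$ with $j\neq i$.
We call it a \emph{dual torus} of the chosen letter.

\begin{lem}\label{standard}
If $\varrho$ is large, then $X_\varrho$ is standard and the class of a regular fiber $F$ is primitive.
\end{lem}

\begin{proof}
We may assume that $\varrho=h_gh_gU$.
The vanishing cycles $c_1,\dots,c_{2g}$ normally generate $\pi_1(\Sigma_g)$, so $X_\varrho\setminus F$ is simply connected.
Hence $X_\varrho$ is simply connected and some class has intersection number $1$ with $F$.
Since $X_\varrho$ is symplectic, $b^+$ is odd.

An annulus around $c_1$, together with the thimbles of the first letters of the two copies of $h_g$, is a sphere of square $-2$.
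A dual torus of one of these letters meets the sphere once.
Smoothing the union of the sphere and two parallel copies of the torus, suitably oriented, gives a surface $S$ of genus $2$ and square $2$.
The nonzero class $[F]$ has square $0$ and is orthogonal to $S$, so $b^+>1$.
By (D2), $X_\varrho$ has simple type.
\end{proof}

For a large relator $\varrho$ we may thus define
\[
\alpha(\varrho)=2^{7g-9}A(X_\varrho,F).
\]
This number is unchanged by $\sim$ and by $\varrho\mapsto\phi(\varrho)$.
By (D4) and Lemma~\ref{standard},
\begin{equation}\label{mult}
\alpha(\varrho_1\varrho_2)=\alpha(\varrho_1)\,\alpha(\varrho_2)\qquad\text{for large }\varrho_1,\varrho_2 .
\end{equation}
The key step is to evaluate $\alpha$.

\begin{thm}\label{formula}
Every large relator $\varrho$ satisfies $\alpha(\varrho)=2^{K^2(\varrho)-\chi(\varrho)}$.
Equivalently, $A(X_\varrho,F)=2^{2+K^2-\chi_h}$, where $K^2$ and $\chi_h$ are the invariants of $X_\varrho$.
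\end{thm}

We first check the formula on finitely many relators.
By (D6) we have $\D_{X_\eta}(tF)=\pm\sinh^{g-1}(2t)$, so $A(X_\eta,F)=2^{1-g}$.
Since $\chi(\eta)=2g$ and $K^2(\eta)=8g-8$, this gives
\begin{equation}\label{eta}
\alpha(\eta)=2^{6g-8}=2^{K^2(\eta)-\chi(\eta)}.
\end{equation}

For $0\leq h\leq[g/2]$, choose a four-holed sphere $P_h\subset\Sigma_g$ as follows.
The complement of $P_0$ is connected.
For $h\geq 1$, the complement of $P_h$ has two components, of genera $h-1$ and $g-h-1$, each with two boundary curves.
In all cases the boundary curves $d_1,\dots,d_4$ are nonseparating.
The interior curves $x_1,x_2,x_3$ are nonseparating too, except that for $h\geq 1$ exactly one of them has type $h$.
Choose $\phi_i\in\Gamma_g$ with $\phi_i(c_1)=d_i$.
By (H2), applied to the first letters of the $\phi_i(\eta)$,
\[
\xi_h:=\phi_1(\eta)\phi_2(\eta)\phi_3(\eta)\phi_4(\eta)\,\eta\ \sim\ t_{d_1}t_{d_2}t_{d_3}t_{d_4}U\eta
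\]
for a positive word $U$ in nonseparating letters.
Put $\ell_h=t_{x_1}t_{x_2}t_{x_3}U\eta$.
This is a large relator, and Proposition~\ref{subst} gives
\begin{equation}\label{ell}
\chi(\ell_h)=10g,\qquad K^2(\ell_h)=40g-39 .
\end{equation}

\begin{lem}\label{lantern}
$\alpha(\ell_h)=2^{K^2(\ell_h)-\chi(\ell_h)}$ for $0\leq h\leq[g/2]$.
\end{lem}

\begin{proof}
Let $X=X_{\xi_h}$, and use the thimbles of the first letters of the four factors $\phi_i(\eta)$.
The moves in (H2) do not change the vanishing paths of these letters.
So $X_{\ell_h}$ is the rational blowdown of $X$ along the sphere $S=\widehat{P}_h$, which is disjoint from a regular fiber $F$.

Let $R$ be $P_h$ or the closure of a component of its complement, oriented as a subsurface of $F_0$.
Let $g_R$ be its genus and $k\in\{2,4\}$ the number of its boundary curves.
The $k$ thimbles in $\widehat R$ belong to different factors of $\xi_h$.
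Hence a dual torus $T$ of one of them meets $\widehat R$ in exactly one point, and we orient $T$ so that $T\cdot\widehat R=1$.
Smoothing the union of $\widehat R$ and $k/2$ parallel copies of $T$ gives a connected surface of genus $g_R+k/2$ and square $0$.
This surface and $T$ are both homologically nontrivial, because their intersection number is $1$.
Applying (D1) to both, we find that every basic class $\kappa$ of $X$ satisfies $\kappa\cdot T=0$ and
\begin{equation}\label{adj}
\kappa\cdot\widehat R\leq 2g_R+k-2=-e(R).
\end{equation}

The classes $[\widehat R]$ add up to $[F]$, since each thimble occurs twice with opposite orientations.
The numbers $-e(R)$ add up to $2g-2$.
So if $\kappa\cdot F=2g-2$, equality holds in \eqref{adj} for every $R$.
In particular $\kappa\cdot S=2$, and therefore $(-1)^{(S\cdot S+\kappa\cdot S)/2}=-1$.

By (D1), the coefficient of $e^{(2g-2)t}$ in $\D_{X,S}(tF)$ is thus the negative of the one in $\D_X(tF)$.
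Now (D5) gives $\alpha(\ell_h)=2\alpha(\xi_h)$.
By \eqref{mult} and \eqref{eta}, this equals $2^{5(6g-8)+1}=2^{30g-39}$, in agreement with \eqref{ell}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formula}]
We first show that $\alpha(\varrho)\neq 0$ for every large relator $\varrho=t_{v_1}\cdots t_{v_n}$.
If $v_i$ has type $h$, then $t_{v_i}$ is a letter of $\nu_i=\psi_i(\ell_h)$ for some $\psi_i\in\Gamma_g$.
By (H2), $\nu_1\cdots\nu_n\sim\varrho V$ for a positive word $V$, which must be a relator.
Then $V\eta$ is large, and \eqref{mult} gives
\[
\alpha(\varrho)\,\alpha(V\eta)=\alpha(\nu_1)\cdots\alpha(\nu_n)\,\alpha(\eta).
\]
The right side is nonzero by Lemma~\ref{lantern} and \eqref{eta}.

We can therefore define
\[
v(\varrho)=\log_2\alpha(\varrho)-K^2(\varrho)+\chi(\varrho)
\]
on large relators.
This function is additive and invariant under $\sim$, so by Lemma~\ref{group}(1) it is induced by a homomorphism $v:Z\to\R$.
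It vanishes on the $[g/2]+2$ elements $\eta,\ell_0,\ell_1,\dots,\ell_{[g/2]}$.

These elements are linearly independent in $Z\otimes\Q$.
Indeed, for $h\geq 1$ the homomorphism $n_h$ takes the value $1$ on $\ell_h$ and vanishes on the others.
Moreover, $(\chi,K^2)$ takes the independent values $(2g,8g-8)$ and $(10g,40g-39)$ on $\eta$ and $\ell_0$.
By Lemma~\ref{group}(2), the elements span $Z\otimes\Q$. Hence $v=0$.

The second form of the statement follows from $K^2(\varrho)-\chi(\varrho)=K^2-\chi_h+7(g-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fibrations of genus $2$ are hyperelliptic and have slope at least $2$ (see \cite{Mo}), so let $g\geq 3$.
Consider the integer polynomial
\[
\Pi(y)=\prod_{j=-(g-1)}^{g-2}(y-2j).
\]
Let $\varrho$ be large, and put $X=X_\varrho$.
Since $F\cdot F=0$, (D1) gives $D_X((1+\mathbf x/2)F^j)=\sum_s a_s(\kappa_s\cdot F)^j$ for all $j\geq 0$.
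The polynomial $\Pi$ vanishes at every possible value of $\kappa_s\cdot F$ other than $2g-2$. Therefore
\[
\bigl|D_X\bigl((1+\mathbf x/2)\,\Pi(F)\bigr)\bigr|=\Pi(2g-2)\,A(X,F)=2^{2g-2}(2g-2)!\;A(X,F).
\]
By (D3), the left side lies in $N^{-1}\Z$ for a positive integer $N$ depending only on $g$.
By Theorem~\ref{formula} it is not zero, so it is at least $1/N$.
Using Theorem~\ref{formula} again, we obtain a constant $B_g$ such that
\begin{equation}\label{bounded}
K^2(\varrho)-\chi(\varrho)\geq -B_g\qquad\text{for every large relator }\varrho .
\end{equation}

Now let $\varrho$ be any positive relator.
Applying \eqref{bounded} to $\varrho^k\eta$ gives
\[
k\,\bigl(K^2(\varrho)-\chi(\varrho)\bigr)+6g-8\geq -B_g
\]
for all $k\geq 1$. Hence $K^2(\varrho)\geq\chi(\varrho)$.

To make the inequality strict we use Monden's construction \cite{Mo}, as in \cite{CK}.
A nonempty positive relator $\varrho$ contains a nonseparating letter \cite{Sm}.
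Choose three conjugates of $\varrho$ that contain, respectively, the letters $t_{x_1},t_{x_2},t_{x_3}$ of the lantern $P_0$.
By (H2), their product is equivalent to $t_{x_1}t_{x_2}t_{x_3}W$ for a positive word $W$.
By Proposition~\ref{subst}, the relator $t_{d_1}t_{d_2}t_{d_3}t_{d_4}W$ has invariants $3\chi(\varrho)$ and $3K^2(\varrho)-1$.
The inequality just proved gives $3K^2(\varrho)-1\geq 3\chi(\varrho)$, so $K^2(\varrho)>\chi(\varrho)$.

The upper bound $m(g)\leq 2$ is the theorem of \cite{CK}. It also follows from Theorem~\ref{geography}.
\end{proof}

\begin{rem}
The relation $(t_{c_1}t_{c_2})^6=t_\gamma$, where $\gamma$ has type $1$, defines an element of $Z$ with signature $-7$ \cite{EN} and length $11$.
It therefore has $\chi=K^2=1$.
This element corresponds to a pencil of elliptic tails, the family that makes the constant $11$ of \cite{CH} sharp, and $\alpha$ takes the value $1$ on it.
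Since Theorem~\ref{formula} is an equality, bounding the denominator of $\alpha$ cannot give a slope bound better than $1$.
A proof of Conjecture~\ref{conj} would need a further ingredient.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{moduli}]
Theorem~\ref{main} gives $n=12\chi_f-K_f^2<11\chi_f$.
Hence $\sigma(X)=4\chi_f-n>-7n/11$.
The class $\delta$ has degree $n$ on $\phi_f(S^2)$, and by Smith's signature formula \cite{Sm} the class $c_1(\mathcal H_g)$ has degree $(\sigma(X)+n)/4=\chi_f$.
So the pairing in question is $a\chi_f-bn\geq b(11\chi_f-n)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{torus}]
Here $g\geq 2$.
Let $Y\to T^2$ have $n$ singular fibers.
Its monodromy is an identity $W=\psi\phi\psi^{-1}\phi^{-1}$ in $\Gamma_g$, where $W$ is a positive word of length $n$.
Put $W_k=W\,\phi(W)\cdots\phi^{k-1}(W)$.
Then $W_k=\psi\phi^k\psi^{-1}\phi^{-k}$, and this is the monodromy of the pullback $Y_k$ of $Y$ by a $k$-fold cyclic covering of the base.
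Fix positive words $p$ and $q$ representing $\psi$ and $\psi^{-1}$.
Then $\varrho_k=W_k\,\phi^k(p)\,q$ is a positive relator.

Both $Y_k$ and $X_{\varrho_k}$ contain the Lefschetz fibration over the disk defined by $W_k$.
Its complement in $Y_k$ is a $\Sigma_g$-bundle over a one-holed torus.
Its complement in $X_{\varrho_k}$ is a Lefschetz fibration over the disk with a fixed number of singular fibers.
The Betti numbers of both complements are bounded independently of $k$.
By Novikov additivity, $\sigma(X_{\varrho_k})=\sigma(Y_k)+O(1)=k\,\sigma(Y)+O(1)$.

The length of $\varrho_k$ is $kn+O(1)$, and $e(Y)=n$.
Hence $K^2(\varrho_k)/k\to K^2(Y)$ and $\chi(\varrho_k)/k\to\chi_h(Y)$ as $k\to\infty$.
The claim now follows from Theorem~\ref{main}.
\end{proof}

The proof of Theorem~\ref{geography} rests on the fact that all powers of a certain positive word of length $10$ are single commutators.
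This device is due to Korkmaz and Ozbagci \cite{KO}, and it was used to build arbitrarily long positive factorizations in \cite{BMV,DKP}.
The role of the $3$-chain relation in producing slope $2$ was found in \cite{CK}.

\begin{proof}[Proof of Theorem~\ref{geography}]
Let $d,e$ be as in Proposition~\ref{subst}(2), and consider
\[
z=(t_{c_1}t_{c_2}t_{c_3})^4t_e^{-1}t_d^{-1}\in Z .
\]
That proposition gives $\chi(z)=1$ and $K^2(z)=2$.
By (H2), $(t_{c_1}t_{c_2}t_{c_3})^4\sim t_{c_1}t_{c_3}u$ for a positive word $u$ of length $10$.
The curves $c_1,c_3,d,e$ are disjoint, so their letters commute in $G$, and
\[
u=z\,(t_dt_{c_1}^{-1})(t_et_{c_3}^{-1}) .
\]

Since $g\geq 3$, both $d\cup c_1$ and $c_3\cup e$ have connected complement.
So there is $\psi\in\Gamma_g$ with $\psi(d)=c_3$ and $\psi(c_1)=e$.
Let $p$ and $q$ be positive words representing $\psi$ and $\psi^{-1}$, and put $\phi=t_dt_{c_1}^{-1}\in G$.
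Then $p\phi^{-1}p^{-1}=t_et_{c_3}^{-1}$, and hence $u^k=z^k\phi^kp\,\phi^{-k}p^{-1}$ for all $k\geq 0$.
The positive word $\omega_k=u^k\,p\,\phi^k(q)$ therefore satisfies
\[
\omega_k=z^k\phi^k(pq)\phi^{-k}=z^k\,pq\qquad\text{in } G,
\]
because $pq$ is central.
Thus $\omega_k$ is a positive relator, and its invariants $(\chi,K^2)$ exceed those of $\omega_0$ by $k(1,2)$.

For integers $k,a,b\geq 0$, consider the relator $\varrho=\omega_k\,h_g^a\,\ell_0^b\,\ell_1$.
It is large, so $X_\varrho$ is simply connected.
It is a fiber sum of nontrivial fibrations, so $X_\varrho$ is minimal \cite{Us}.
It has a separating letter, and a component of the corresponding singular fiber has square $-1$, so $X_\varrho$ is non-spin.

Put $x_0=\chi(\omega_0\ell_1)$ and $r_0=K^2(\omega_0\ell_1)-2x_0$.
By \eqref{ell}, setting $s=a+10b$, we have
\[
\chi(\varrho)=x_0+k+gs,\qquad K^2(\varrho)-2\chi(\varrho)=r_0+(2g-4)s+b .
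\]
Fix an integer $b_0\geq 0$ with $g(r_0+b_0)\geq(2g-4)x_0$, and let
\[
C_g=r_0+(20g-39)(b_0+2g-4).
\]

Let $(x,y)$ be as in the theorem, and put $r=y-2x$.
The two hypotheses say that $r\geq C_g$ and $gr\leq(2g-4)x$.
Choose $b\equiv r-r_0\pmod{2g-4}$ with $b_0\leq b<b_0+2g-4$, and define the integers
\[
s=\frac{r-r_0-b}{2g-4},\qquad a=s-10b,\qquad k=x-x_0-gs .
\]
Then
\begin{align*}
(2g-4)\,a&=r-r_0-(20g-39)b\geq 0,\\
(2g-4)\,k&=\bigl((2g-4)x-gr\bigr)+\bigl(g(r_0+b)-(2g-4)x_0\bigr)\geq 0 .
\end{align*}
So $a,k\geq 0$, and the corresponding relator has $(\chi(\varrho),K^2(\varrho))=(x,y)$.
\end{proof}

\begin{rem}
By Xiao's inequality \cite{Xi}, the fibrations of Theorem~\ref{geography} with $y<(4-4/g)x$ are not holomorphic.
\end{rem}

\end{document}
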